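# The Tracy–Widom law as a finite-sample bound at the edge of the classical ensembles

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, on an explicit scale, the largest eigenvalue of the Gaussian, Laguerre and Jacobi ensembles, real or complex, is stochastically smaller than its Tracy–Widom limit. The inequality holds in every dimension and at every quantile, with no error term. It yields largest root tests that are valid at finite sample sizes, and sharp nonasymptotic bounds for the extreme singular values of Gaussian matrices. For GUE, the convergence to the limit is monotone in $N$.

## 1. Introduction

The distributions $F_1$ and $F_2$ of Tracy and Widom (1994a, 1996) are limits, but they are applied to matrices of fixed and often small size. With suitable centering, the error is $O(N^{-2/3})$ [El Karoui (2006), Johnstone (2008), Ma (2012), Johnstone and Ma (2012)]. A rate, however, guarantees nothing at a given $N$.

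Numerical work points to something stronger. Johnstone and Ma (2012) remark on the common sign of the errors in their tables. Johnstone (2009) finds the Tracy–Widom version of Roy's test conservative in most, though not all, of the cases he computes. This article shows that, on the right scale, the error always has the conservative sign.

Throughout, $\beta=1$ in the real (orthogonal) case, $\beta=2$ in the complex (unitary) case, and $x_{(1)}$ is the largest eigenvalue. The ensembles $\mathrm{GOE}_N$ and $\mathrm{GUE}_N$ have densities proportional to $\prod_i e^{-\beta x_i^2/2}\prod_{i<j}|x_i-x_j|^\beta$.

**Theorem 1.** *For the Gaussian ensembles, let*
$$G_{N,\beta}(s)=P\{x_{(1)}\le \sqrt{2N}+2^{-1/2}N^{-1/6}s\}.$$
*Then, for all $N\ge1$ and $s\in\mathbb R$,*
$$G_{N,1}(s)\ge F_1(s),\qquad G_{N,2}(s)\ge G_{N+1,2}(s)\ge F_2(s).$$

**Theorem 2.** *Let $d_{\max}$ and $d_{\min}$ be the extreme singular values of an $n\times p$ matrix, $n\ge p\ge1$, whose entries are independent standard real or complex Gaussians with $E|g|^2=1$. Put $d_+=\sqrt n+\sqrt p$ and $\tau_+=\frac12(p^{-1/2}+n^{-1/2})^{1/3}$. Then*
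$$P\{d_{\max}\le d_++\tau_+s\}\ge F_\beta(s)\quad(s\ge0),\qquad P\{d_{\max}\le d_+e^{\tau_+s/d_+}\}\ge F_\beta(s)\quad(s\in\mathbb R).$$
*Let $m=n$ if $\beta=2$ and $m=n-1$ if $\beta=1$. If $m>p$, then*
$$P\{d_{\min}\ge \sqrt m-\sqrt p-\tfrac12(p^{-1/2}-m^{-1/2})^{1/3}s\}\ge F_\beta(s)\qquad(s\ge0).$$

These bounds by $F_\beta$ are limits of one result for the Jacobi ensembles $\mathrm{JOE}_N(a,b)$ and $\mathrm{JUE}_N(a,b)$. Their densities on $(0,\infty)^N$ are proportional to
$$\prod_i x_i^{\beta(a+1)/2-1}(1+x_i)^{-\beta(2N+a+b)/2}\prod_{i<j}|x_i-x_j|^\beta .$$
This is the law of the nonzero eigenvalues of $\mathbf E^{-1}\mathbf H$, for independent $p$-variate Wishart matrices $\mathbf H$ and $\mathbf E$ with a common covariance and with $n$ and $m$ degrees of freedom. The parameters are $N=\min(n,p)$, $a=|n-p|$ and $b=m-p$. Thus $x_{(1)}$ is Roy's largest root.

Let $N\ge1$, $a\ge0$, $b\ge1$. Define the edges $\mu>\nu\ge0$ by
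$$\mu,\ \nu=b^{-2}\Big(\sqrt{(N+a)(N+b)}\pm\sqrt{N(N+a+b)}\Big)^2,$$
and set
$$f(x)=x(1+x),\qquad D(x)=b^2(x-\mu)(x-\nu),\qquad t(x)=\log\frac{x}{1+x},$$
$$K=b^2(\mu-\nu),\qquad A_0=\{Kf(\mu)/4\}^{1/3}.$$
Our scale $\zeta=\zeta_{N,a,b}$ is the Liouville–Green variable to the right of the edge, continued linearly in $t$ to the left:
$$\frac43\zeta(x)^{3/2}=\int_\mu^x\frac{\sqrt{D(y)}}{f(y)}\,dy\quad(x\ge\mu),\qquad \zeta(x)=A_0\{t(x)-t(\mu)\}\quad(x\le\mu).\tag{1}$$

**Theorem 3.** *Let $x_{(1)}$ come from $\mathrm{JUE}_N(a,b)$ if $\beta=2$, and from $\mathrm{JOE}_N(a,b+1)$ if $\beta=1$. Then*
$$P\{x_{(1)}\le x\}\ge F_\beta(\zeta(x))\qquad\text{for all }x>0.$$

Three points deserve comment. First, $1-F_1(\zeta(x_{(1)}))$ is a valid $p$-value for Roy's test whenever $m\ge p+2$. Theorem 2 does the same for the largest root test in principal components analysis.

Second, the inequalities become equalities in the Tracy–Widom limit, so $F_\beta$ cannot be replaced by a larger function.

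Third, in the real case Theorems 1–3 omit the half-integer correction responsible for the $O(N^{-2/3})$ rate. They are therefore conservative by an amount of order $N^{-1/3}$. We do not claim that the usual corrected approximation is conservative; on the logit scale it is not [Johnstone (2009), Table 1]. To the right of the edge, however, validity and second order accuracy can be had together. Let $q$ be the Hastings–McLeod function, recalled in Section 2.

**Theorem 4.** *Let $N\ge3$ and $b\ge6$, and put $\zeta_0=\zeta_{N,a,b}$ and $\zeta_1=\zeta_{N-1,a,b+2}$. For $\mathrm{JOE}_N(a,b+1)$ and $x\ge\mu$,*
$$P\{x_{(1)}\le x\}\ge\{F_2(\zeta_0(x))F_2(\zeta_1(x))\}^{1/4}\exp\Big\{-\frac12\int_x^\infty\Big[\frac12\sum_{j=0}^1\zeta_j'(y)^2\,q(\zeta_j(y))^2\Big]^{1/2}dy\Big\}.$$

If the quadratic mean in the integral were an arithmetic mean, the right side would be $\{F_1(\zeta_0)F_1(\zeta_1)\}^{1/2}$. In the Tracy–Widom regime it agrees with the approximation of Johnstone (2008) to within $O(N^{-2/3})$; see the end of Section 4.

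*Outline of proof.* In the unitary case, the logarithmic derivative of the distribution function satisfies a Painlevé equation which determines the square of its second derivative. We show that this function is convex. The equation then obeys a maximum principle, and we build barriers for it from the limiting solution. A barrier on a cube root scale gives the bound up to the edge, and one on the Liouville–Green scale continues it to the right.

In the orthogonal case, an exact identity links the real ensembles of sizes $N$ and $N+1$ to the complex ensemble of size $N$. With a correlation inequality, it turns the formula $F_1^2=F_2\exp(-\int q)$ into an inequality at finite $N$.

Section 2 collects properties of $q$ and $\zeta$, which are proved in Appendix A. Sections 3 and 4 treat the unitary and orthogonal cases, and Section 5 deduces Theorems 1 and 2.

*Related work.* Gaussian comparison and concentration give $P\{d_{\max}>d_++u\}\le e^{-u^2/2}$ [Davidson and Szarek (2001)], which does not see the scale $\tau_+$. Bounds on that scale, with unspecified constants, are due to Aubrun (2005) and Ledoux and Rider (2010). In the complex Laguerre case, superadditivity bounds the tail by the exponential of the large deviation rate [Johansson (2000)], a bound that is trivial at the edge. Baslingker et al. (2024) and Baslingker (2026) obtain tails $\exp\{-(1-\varepsilon)\frac{2\beta}3s^{3/2}\}$ for large $s$ and $N$, also for other values of $\beta$. Asymptotic corrections to $F_\beta$ are computed by Choup (2006) and Bornemann (2024). We know of no earlier result in which $F_\beta$ itself is the bound. A deterministic forerunner is the comparison of Hermite and Airy zeros by Sturm's method [Szegő (1967), Theorem 6.32].

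## 2. The limit laws and the Liouville–Green variable

Let $q$ solve $q''=sq+2q^3$, with $q\sim\mathrm{Ai}$ at $+\infty$. Then $q>0$, and $s+2q^2\to0$ as $s\to-\infty$ [Hastings and McLeod (1980), Deift and Zhou (1995)]. With $R(s)=\int_s^\infty q^2=q'^2-sq^2-q^4$, the limit laws are given by
$$-\log F_2(s)=\int_s^\infty R,\qquad -2\log F_1(s)=\int_s^\infty (R+q).\tag{2}$$
Put $w=-q'/q$ and $r=R/q^2$. Then
$$w^2=s+r+q^2.\tag{3}$$

**Lemma 1.**

(a) *$w$ is positive and nondecreasing, and $2wr\le1$.*

(b) *$R(s)\ge s^2/4$ for $s\le0$.*

(c) *For $s\ge0$, we have $w>0.729$ and $q^2\le\frac7{24}w^2$.*

A dot denotes $d/dt=f\,d/dx$. Let $A=\dot\zeta$. This function is continuous, equals $A_0$ for $x\le\mu$, and satisfies $D=4\zeta A^2$ for $x\ge\mu$. For $x>\mu\ge y$, put
$$\alpha=\frac{fA'}{A^2},\qquad \gamma_y=\frac{f}{(x-y)A}.$$

**Lemma 2.** *On $(\mu,\infty)$ the function $A$ is concave in $x$, and*
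$$\frac{2f'}{5A}\le\alpha\le\gamma_\nu\le\gamma_\mu,\qquad \gamma_\mu+\gamma_\nu=2\alpha+\frac1\zeta.\tag{4}$$
*In particular, $A$ is nondecreasing on $(0,\infty)$. If $4/b+1/N\le1$, then $Aq(\zeta)$ is nonincreasing on $(\mu,\infty)$.*

## 3. Unitary case

For $\mathrm{JUE}_N(a,b)$, let
$$\sigma(x)=f(x)\frac{d}{dx}\log P\{x_{(1)}\le x\}.$$
By (2), the case $\beta=2$ of Theorem 3 follows on integrating the next bound in $t$.

**Proposition 1.** *For all $x>0$, we have $\sigma\le AR(\zeta)$.*

The proof has five steps. Put $M=2N+a+b$.

**1°. Polynomials on a truncated interval.** Let $W(y)=y^a(1+y)^{-M}$ and $b_k=M-a-2k$, so that $b_N=b$. Let $\pi_k(y)=y^k-S_ky^{k-1}+\cdots$ be the monic orthogonal polynomials for $W$ on $[0,x]$, with squared norms $h_k$.

As functions of $t(y)$, the $\psi_k=(fW/h_k)^{1/2}\pi_k$ are orthonormal on $(-\infty,t(x))$ and decay exponentially at $-\infty$. Their endpoint values $\phi_k=\psi_k(x)$ are positive. We have
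$$f\frac d{dy}\big[(fW)^{1/2}y^k\big]=(fW)^{1/2}\Big[\Big(k+\frac{a+1}2\Big)y^k-\frac{b_{k+1}}2y^{k+1}\Big].\tag{5}$$
Integration by parts gives $\langle\dot\psi_j,\psi_k\rangle+\langle\psi_j,\dot\psi_k\rangle=\phi_j\phi_k$. Hence, with $\kappa_k=\frac12b_k(h_k/h_{k-1})^{1/2}$ and $\kappa_0=0$,
$$\dot\psi_k=\kappa_k\psi_{k-1}-\kappa_{k+1}\psi_{k+1}+\phi_k\Big(\frac12\phi_k\psi_k+\sum_{j<k}\phi_j\psi_j\Big).\tag{6}$$

In (6) the endpoint is held fixed. Differentiating the orthonormality relations shows that the derivative of $\psi_k$ with respect to the endpoint $t(x)$ is minus the last term of (6). This gives the familiar equations of Toda type,
$$\dot\phi_k=\kappa_k\phi_{k-1}-\kappa_{k+1}\phi_{k+1},\qquad \dot h_k=h_k\phi_k^2.\tag{7}$$
Let $Z_{k,2}=h_0\cdots h_{k-1}$ and $\sigma_k=\dot Z_{k,2}/Z_{k,2}$. Then
$$\sigma_k=\sum_{j<k}\phi_j^2,\qquad V_k:=-\dot\sigma_k=2\kappa_k\phi_k\phi_{k-1}.\tag{8}$$

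Since $P\{x_{(1)}\le x\}$ is proportional to $Z_{N,2}$, we have $\sigma=\sigma_N$. Thus $\sigma>0$ and $\sigma'<0$ on $(0,\infty)$. By scaling, $Z_{N,2}$ is $x^{N(N+a)}$ times a positive analytic function. So $\sigma$ is analytic on $[0,\infty)$, with $\sigma(0)=N(N+a)$. The density of $x_{(1)}$ is $O(x^{-b-2})$ at infinity, so $\sigma(\infty)=0$.

**2°. The Painlevé equation.** We use the equation of Haine and Semengue (1999), as stated by Chen and Zhang [(2010), Theorem 1]. Put $\theta=x/(1+x)$ and $d=(b^2-a^2)/4$. Then
$$H(\theta)=\theta(\theta-1)\frac{d}{d\theta}\log Z_{N,2}-\frac{M^2\theta}4+\frac{M^2}8+\frac d2$$
satisfies
$$H'\{\theta(\theta-1)H''\}^2+\Big\{H'[2H-(2\theta-1)H']+\frac{M^2d}4\Big\}^2=\Big(H'+\frac{M^2}4\Big)^2\prod_\pm\Big(H'+\frac{(a\pm b)^2}4\Big).$$
They assume $a>0$, and the case $a=0$ follows by continuity.

Set $v=-\sigma'$ and $\rho=\sigma+xv$. Then
$$H'=\rho+v-M^2/4,\qquad 2H-(2\theta-1)H'=v-\rho+d,\qquad \theta(\theta-1)H''=f\sigma''.$$
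As $\sigma$ is not affine, $H'\not\equiv0$. Cancelling this factor, we obtain, on $[0,\infty)$,
$$(f\sigma'')^2=\mathcal P(v,\rho),\tag{9}$$
where
$$\begin{aligned}\mathcal P(v,\rho)&=(\rho+v)(b^2\rho+a^2v+4\rho v)-M^2\rho v\\&=b^2(\rho-\mu v)(\rho-\nu v)+4v\rho(\rho+v).\end{aligned}\tag{10}$$

**3°. Convexity.**

**Lemma 3.** *On $[0,\infty)$ we have $\sigma''\ge0$ and $0<v\le K/4$.*

*Proof.* At $x=0$ we have $\mathcal P=0$, whereas $\mathcal P(0,\rho)=b^2\rho^2>0$. So $v$ and $\rho$ are positive on all of $[0,\infty)$. Put $\xi=1/(\rho+v)$ and $\vartheta=\rho\xi\in(0,1)$. By (10),
$$\mathcal P=\rho v\Big\{\frac4\xi-g(\vartheta)\Big\},\qquad g(\vartheta)=M^2-\frac{a^2}\vartheta-\frac{b^2}{1-\vartheta},$$
and $g$ is concave.

Suppose that $\sigma''<0$ on a maximal interval $(x_1,x_2)\subset(0,\infty)$. Since $\sigma$ is positive and decreasing, $x_2<\infty$. By (9), $\mathcal P=0$ at both ends. Inside the interval $v'>0$, and
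$$\vartheta'=-\sigma\xi^2v',\qquad \xi'=-(1+x)\xi^2v'.$$
So $\vartheta$ strictly decreases with $x$, while $d\xi/d\vartheta=(1+x)/\sigma$ strictly increases. Thus $\xi$ is a strictly concave function of $\vartheta$.

At both ends $\xi=4/g(\vartheta)$. Hence $g>0$ between them, and $4/g$ is convex there. It follows that $\xi>4/g$ inside the interval, so that $\mathcal P<0$. This contradicts (9).

Consequently $v\le v(0)$. At $x=0$, with $y=\rho/v>0$, the equation $\mathcal P=0$ reads $4vy(1+y)=b^2(\mu-y)(y-\nu)$. This forces $\nu<y<\mu$, and the right side is at most $Ky$. Hence $v(0)\le K/4$. ∎

We use the following argument twice. Let $\tilde\sigma\ge0$ be continuous on $[x_0,\infty)$ and smooth in the interior, with $\sigma(x_0)\le\tilde\sigma(x_0)$. Define $\tilde v$ and $\tilde\rho$ from $\tilde\sigma$ as above. If $\sigma>\tilde\sigma$ somewhere, then $\sigma-\tilde\sigma$ has a positive interior maximum, because $\sigma(\infty)=0$. At that point
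$$\tilde v=v>0,\qquad \tilde\rho<\rho,\qquad \tilde\sigma''\ge\sigma''\ge0.\tag{11}$$
To prove $\sigma\le\tilde\sigma$, it therefore suffices to rule out (11).

**4°. The cube root barrier.** Let
$$c=\frac12\Big(\frac1\mu+\frac1{1+\mu}\Big),\qquad \ell=1+c(x-\mu),\qquad \lambda=\rho-\mu v,\qquad L=v+c\lambda=\ell v+c\sigma .$$
Since $\ell$ is the average of $x/\mu$ and $(1+x)/(1+\mu)$, we have $\ell>0$ and $f\le f(\mu)\ell^2$. Also
$$\rho(\rho+v)=f(\mu)L^2-\frac{\lambda^2}{4f(\mu)},$$
$$b^2(\rho-\mu v)(\rho-\nu v)=K\lambda L+K\lambda^2\Big(\frac1{\mu-\nu}-c\Big)\ge K\lambda L+\frac{K\lambda^2}{2f(\mu)}.$$
As $v\le K/2$, it follows from (9) that
$$\{f(\mu)\ell^2\sigma''\}^2\ge\mathcal P_0(v,\rho):=L\,\{K\lambda+4f(\mu)vL\}.\tag{12}$$

Put $\tau=f(\mu)/A_0$ and $\varepsilon=c\tau/3$, so that $K=4A_0^2/\tau$. Appendix B checks that $\varepsilon^3\le1/3$. Define
$$z=\ell^{-1/3},\qquad s=\frac{1-z}{\varepsilon},\qquad \tilde\sigma=A_0z^{-2}R(s).$$
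The cube root recalls the transformation of Wilson and Hilferty (1931). We claim that $\sigma\le\tilde\sigma$ on $[0,\infty)$.

At $x=0$ we have $\mathcal P_0\le\mathcal P=0$. This says that $L\le v/(1+k_0v)$, where $k_0=4cf(\mu)/K$. Maximizing $v/(1+k_0v)-\ell v$ over $v$, we find
$$\sigma(0)\le\frac{(1-\ell^{1/2})^2}{ck_0}=\frac{A_0(1-\ell^{1/2})^2}{9\varepsilon^2}\le\frac{A_0(1-\ell^{1/3})^2}{4\varepsilon^2}=\frac{A_0s^2}{4z^2}\le\tilde\sigma(0).$$
Here we used $\ell<1$ and Lemma 1(b).

Now suppose that (11) holds at some point. Evaluate $q,w,r$ at $s$, and let $u=\varepsilon r/z$. Since $ds/dx=z^4/\tau$,
$$\tilde v=\frac{A_0q^2}\tau z^2(1-2u),\qquad \tilde L=\frac{A_0q^2}\tau\,\frac{1+u}z,\qquad f(\mu)\ell^2\tilde\sigma''=C\Big(w-\frac{u^2}r\Big),$$
where $C=2A_0^2q^2/\tau$. By (11), $0<u<1/2$ and $w\ge u^2/r$.

Let $G=(1+u)^2(1-2u)=1-3u^2-2u^3$. Using $\tilde\lambda=(\tilde L-\tilde v)/c$, and then (3) in the form $q^2=w^2-(1-z+zu)/\varepsilon$, we get
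$$\begin{aligned}\frac{\mathcal P_0(\tilde v,\tilde\rho)}{C^2}&=Gq^2+\frac1{3\varepsilon}\Big\{\frac{(1+u)^2}{z^2}-z(1+u)(1-2u)\Big\}\\&=Gw^2+\frac1{3\varepsilon}\Big\{\frac{(1+u)^2}{z^2}+\frac{2zG(1-\frac32u^2)}{1+u}-3G\Big\}.\end{aligned}$$

On the other hand, $(1-2u^2)^2=G+8u^5-u^2(2u-1)^2(2u+1)$. Two applications of $2wr\le1$ give
$$\Big(w-\frac{u^2}r\Big)^2\le w^2(1-2u^2)^2\le Gw^2+8u^5w^2\le Gw^2+\frac{2\varepsilon^2u^3}{z^2}.$$
Since $6\varepsilon^3\le2$, we conclude that
$$\begin{aligned}3\varepsilon\Big\{\frac{\mathcal P_0(\tilde v,\tilde\rho)}{C^2}-\Big(w-\frac{u^2}r\Big)^2\Big\}&\ge\frac{(1+u)^2(1-2u^3)}{z^2}+\frac{2zG(1-\frac32u^2)}{1+u}-3G\\&\ge3\big\{G^2(1-2u^3)(1-\tfrac32u^2)^2\big\}^{1/3}-3G\ \ge\ 0.\end{aligned}$$
The second inequality is that of the arithmetic and geometric means. The third holds because $(1-2u^3)(1-\frac32u^2)^2\ge G$.

Thus $\mathcal P_0(v,\tilde\rho)\ge\{f(\mu)\ell^2\tilde\sigma''\}^2$. As $\tilde L>0$, both factors of $\mathcal P_0$ are nonnegative at $\tilde\rho$, and both increase strictly with $\rho$. By (11) we obtain $\mathcal P_0(v,\rho)>\{f(\mu)\ell^2\sigma''\}^2$. This contradicts (12) and proves the claim.

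For $x\le\mu$ we have $z\ge1$ and $\zeta'=A_0/f\ge z^6/\tau\ge ds/dx$. Both $\zeta$ and $s$ vanish at $\mu$, so $\zeta\le s$. Hence $\sigma\le A_0R(\zeta)$, which is Proposition 1 on $(0,\mu]$.

**5°. The Liouville–Green barrier.** On $[\mu,\infty)$ take $\tilde\sigma=AR(\zeta)$. Step 4° gives $\sigma(\mu)\le\tilde\sigma(\mu)$. Suppose that (11) holds at some $x>\mu$, and now evaluate $q,w,r$ at $\zeta$. Differentiation gives
$$\tilde v=\frac{A^2q^2}f(1-r\alpha),\qquad \tilde\rho-y\tilde v=(x-y)\frac{A^2q^2}f\{1+r(\gamma_y-\alpha)\}.$$
By Lemma 2,
$$f\tilde\sigma''=fA''R+\frac{A^3q^2}f\Big(2w-3\alpha+\frac{f'}A\Big)\le C_1\Big(w-\frac\alpha4\Big),\qquad C_1=\frac{2A^3q^2}f.$$
So (11) implies $0<r\alpha<1$ and $\alpha\le4w$.

Insert these expressions into the second line of (10), with $y=\mu,\nu,0,-1$. All the factors are positive. Using $D=4\zeta A^2$, then (4) and (3), we get
$$\begin{aligned}\frac{\mathcal P(\tilde v,\tilde\rho)}{C_1^2}&\ge\zeta\{1+r(\gamma_\mu-\alpha)\}\{1+r(\gamma_\nu-\alpha)\}+q^2(1-r\alpha)^3\\&\ge\zeta+r+q^2(1-r\alpha)^3\\&\ge w^2-q^2\min(1,3r\alpha).\end{aligned}$$
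By Lemma 1(a), (c), and since $\alpha\le4w$,
$$q^2\min(1,3r\alpha)\le\frac{3q^2}{2w}\min(w,\alpha)\le\frac{7w}{16}\min(w,\alpha)\le w^2-\Big(w-\frac\alpha4\Big)^2.$$
Hence $\mathcal P(v,\rho)>\mathcal P(v,\tilde\rho)\ge(f\tilde\sigma'')^2\ge(f\sigma'')^2$. This contradicts (9) and completes the proof of Proposition 1. ∎

## 4. Orthogonal case

We keep the notation of Section 3, and let
$$Z_{k,1}(x)=\int_{0<y_1<\cdots<y_k<x}\ \prod_{i<j}(y_j-y_i)\prod_i\Big(\frac{W(y_i)}{f(y_i)}\Big)^{1/2}dy,\qquad \Sigma_k=\frac{2\dot Z_{k,1}}{Z_{k,1}}.$$
For $\mathrm{JOE}_N(a,b+1)$,
$$-2\log P\{x_{(1)}\le x\}=\int_{t(x)}^0\Sigma_N\,dt.\tag{13}$$

**1°. An identity.** This pairing of orthogonal and unitary weights is the one used by Adler et al. (2000) and Forrester and Rains (2001). Related formulas for finite GOE appear in Tracy and Widom (1996).

**Proposition 2.** *We have $(\Sigma_N-\sigma_N)(\Sigma_{N+1}-\sigma_N)=V_N$, and*
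$$\Sigma_N\le\sigma_N+\sqrt{V_N}.$$

*Proof.* Write $\Omega(g_1,\dots,g_k)$ for the integral of $\det[g_i(t_j)]$ over $t_1<\cdots<t_k<t$. For the smooth, exponentially decaying functions considered here,
$$\Omega(g_1,\dots,g_k,\dot g)=g(t)\,\Omega(g_1,\dots,g_k)-2\sum_{i=1}^k(-1)^{k-i}\langle g,g_i\rangle\,\Omega(g_1,\dots,\widehat{g_i},\dots,g_k).\tag{14}$$
To see this, expand along the row of $\dot g$ and integrate its argument between the neighboring variables. This multiplies $\det[g_i(t_j)]_{i,j\le k}$ by $g(t)-2\sum_j(-1)^{k-j}g(t_j)$. Expand the $j$th term along column $j$. The sum over $j$ then lets the argument of $g$ range over all of $(-\infty,t)$, which gives (14).

Let $Y_k=\Omega(\psi_0,\dots,\psi_{k-1})=Z_{k,1}/Z_{k,2}^{1/2}$, with $Y_0=1$, and let $\eta_k=2Y_{k-1}/Y_k>0$. Apply (14) to $\psi_0,\dots,\psi_{k-1}$ and $g=\psi_{k-1}$. By (6), the result is $-\kappa_kY_{k+1}=\phi_{k-1}Y_k-2Y_{k-1}$, that is,
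$$\eta_k=\phi_{k-1}+2\kappa_k/\eta_{k+1}.$$

Next, hold the functions $\psi_j$ fixed and translate the variables of integration. This gives
$$\tfrac12\Sigma_kY_k=\sum_{j<k}\Omega(\psi_0,\dots,\dot\psi_j,\dots,\psi_{k-1}).$$
For $j\le k-2$ the summand is $\frac12\phi_j^2Y_k$, by (6). For $j=k-1$ it is $\phi_{k-1}Y_{k-1}$, by (14). Therefore
$$\Sigma_k-\sigma_{k-1}=\phi_{k-1}\eta_k,\qquad \Sigma_k-\sigma_k=\phi_{k-1}(\eta_k-\phi_{k-1})=\frac{2\kappa_k\phi_{k-1}}{\eta_{k+1}}.\tag{15}$$
With (8), this proves the identity and shows that both its factors are positive.

It remains to show that $\Sigma_N\le\Sigma_{N+1}$. The ratio $Z_{N+1,1}/Z_{N,1}$ is the conditional expectation, given $y_N\le x$, of the increasing function
$$\int_0^\infty\prod_{i=1}^N(y_i-y)_+\Big(\frac{W(y)}{f(y)}\Big)^{1/2}dy.$$
The density of the ordered eigenvalues is log-supermodular. So increasing functions are positively correlated under it, and under its restriction to $\{y_N\le x'\}$ for any $x'$ [the FKG inequality; Karlin and Rinott (1980)]. Since $\{y_N\le x\}$ is a decreasing event, the conditional expectation is nondecreasing in $x$. ∎

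**2°. Proof of Theorem 3 for $\beta=1$.** Proposition 1 bounds $\sigma$ but not its derivative, so we use a majorization argument of Hardy–Littlewood–Pólya type. Since $A$ is nondecreasing, for every $t_0<0$,
$$\int_{t_0}^0\frac{V_N}A\,dt\le\frac{\sigma}{A}\Big|_{t_0}\le R(\zeta)\big|_{t_0}=\int_{t_0}^0Aq(\zeta)^2\,dt.$$
A nonnegative nondecreasing function $g$ is a superposition of indicators of such intervals. Hence
$$\int_{t_0}^0\frac{V_N}A\,g\,dt\le\int_{t_0}^0Aq(\zeta)^2g\,dt.\tag{16}$$
With $g=1/q(\zeta)$, we obtain
$$\int_{t(x)}^0\sqrt{V_N}\,dt\le\frac12\int_{t(x)}^0\Big\{Aq(\zeta)+\frac{V_N}{Aq(\zeta)}\Big\}dt\le\int_{\zeta(x)}^\infty q.$$
By Propositions 1 and 2, the right side of (13) is at most $\int_{\zeta(x)}^\infty(R+q)$. In view of (2), this proves Theorem 3. ∎

**3°. A symmetric bound.** We show that, for $N\ge2$ and $x\ge\mu$,
$$\Sigma_N\le\tfrac12(\sigma_N+\sigma_{N-1})+\bar V^{1/2},\qquad \bar V=\tfrac12(V_N+V_{N-1}).\tag{17}$$
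Put $\phi=\phi_{N-1}$, $\chi=\eta_N-\phi/2$ and $Q=(\kappa_N\phi_N+\kappa_{N-1}\phi_{N-2})/\phi$. By (8) and (15),
$$\Sigma_N=\tfrac12(\sigma_N+\sigma_{N-1})+\phi\chi,\qquad \bar V=\phi^2Q.$$
So we must show that $\chi\le Q^{1/2}$.

Since $2\dot Y_k/Y_k=\Sigma_k-\sigma_k$, (15) gives $\dot\eta_N=\kappa_{N-1}\phi_{N-2}-\frac12\phi\eta_N(\eta_N-\phi)$. Combining this with (7),
$$\dot\chi=\tfrac12\phi\,\big(Q+\tfrac14\phi^2-\chi^2\big).\tag{18}$$

To bound $Q$, compare the coefficients of $y^k$ in (6), using (5). This gives
$$b_{k+1}S_{k+1}-b_kS_k=2k+a+1-\phi_k^2,$$
and so $bS_N=N(N+a)-\sigma_N$. Consequently
$$(b+2)(S_N-S_{N-1})\le\frac{2N(N+a)}b+2N+a=\frac{b(\mu+\nu)}2.$$
The three-term recurrence and $b_{N-1}>b$ now give, for $x\ge\mu$,
$$Q\ge\frac b2\{x-(S_N-S_{N-1})\}\ge\frac{b(\mu-\nu)}4=\frac K{4b}=:\chi_*^2.$$

By (18), $\chi$ cannot cross the level $\chi_*$ downward on $[\mu,\infty)$. Appendix B shows that $\chi(\infty)=\eta_N(\infty)<\chi_*$. Hence $\chi\le\chi_*\le Q^{1/2}$ on $[\mu,\infty)$, which proves (17).

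**4°. Proof of Theorem 4.** Let $\omega_j=\dot\zeta_j\,q(\zeta_j)$ and $\omega^2=\frac12(\omega_0^2+\omega_1^2)$. The parameters $(N-1,a,b+2)$ have the same $M$ as $(N,a,b)$. Their polynomial is $D+4(b+1)f$, so their upper edge is below $\mu$. Both sets of parameters satisfy the last condition of Lemma 2. Thus $\omega$ is nonincreasing for $x\ge\mu$.

Apply (16) to each set of parameters, with $g=\dot\zeta_j/\omega$, and average. This gives $\int\bar V/\omega\,dt\le\int\omega\,dt$ over $(t(x),0)$. Hence $\int\bar V^{1/2}dt\le\int\omega\,dt$. The theorem follows from (13), (17) and Proposition 1. ∎

*Accuracy.* Let $a=O(N)$, let $b$ be of order $N$, and let $\zeta_0(x)\ge0$ stay bounded. Near the edge, the Liouville–Green variable is $N^{2/3}$ times a smooth function of $(x,a/N,b/N)$. So, where $\zeta_0\le\log N$,
$$\zeta_1-\zeta_0=O(N^{-1/3}),\qquad \omega_1/\omega_0=1+O\big(N^{-1/3}(1+\zeta_0)\big).$$
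The remaining range contributes less than any power of $N^{-1}$. Replacing the quadratic mean by the arithmetic mean therefore changes the bound by $O(N^{-2/3})$. By Taylor expansion about the midpoint, the bound equals $F_1(\zeta_{N-1/2,a,b+1}(x))+O(N^{-2/3})$. The edge and slope of $\zeta_{N-1/2,a,b+1}$ give exactly the centering and scaling of Johnstone (2008).

## 5. Laguerre and Gaussian cases

**Proof of Theorem 2.** Take $N=p$ and $a=n-p$, and let $b\to\infty$. By the law of large numbers for $\mathbf E$, we have $bx_{(1)}\to d_{\max}^2$ in distribution.

Put $bx=z^2$ and $d_-=\sqrt n-\sqrt p$. For $z\le d_+$, the limit of (1) is $\zeta=(d_+/\tau_+)\log(z/d_+)$. For $z\ge d_+$, it is given by
$$\frac43\zeta^{3/2}=2\int_{d_+}^z\{(u-d_+)J_+(u)\}^{1/2}du,\qquad J_+(u)=(u+d_+)\Big(1-\frac{d_-^2}{u^2}\Big).$$
The function $J_+$ is increasing, and $J_+(d_+)=\tau_+^{-3}$. So $\zeta\ge(z-d_+)/\tau_+$ for $z\ge d_+$, and both bounds on $d_{\max}$ follow from Theorem 3.

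For $d_{\min}$, take $N=p$ and $b=m-p$, and let $a\to\infty$. Then $a/x_{(1)}\to d_{\min}^2$ in distribution. Now put $d_\pm=\sqrt m\pm\sqrt p$ and $a/x=z^2$. For $0<z\le d_-$, the limit of (1) is
$$\frac43\zeta^{3/2}=2\int_z^{d_-}\{(d_--u)J_-(u)\}^{1/2}du,\qquad J_-(u)=\frac{u+d_-}{u^2}(d_+^2-u^2).$$
Here $J_-$ is decreasing, and $J_-(d_-)=8/(p^{-1/2}-m^{-1/2})$. The last bound follows in the same way. ∎

**Proof of Theorem 1.** Fix $p=N$ and let $n\to\infty$. By the central limit theorem, $\sqrt2(d_{\max}-\sqrt n)$ converges in distribution to the largest eigenvalue of the Gaussian ensemble. The second bound of Theorem 2 then gives $G_{N,\beta}\ge F_\beta$.

For monotonicity, let $\sigma$ now be the logarithmic derivative of $P\{x_{(1)}\le x\}$ for $\mathrm{GUE}_N$. In both limits just taken, the logarithm of the distribution function converges locally uniformly, and the rescaled polynomial $f$ converges. So the convexity in Lemma 3 passes to $\sigma$, in the sense of distributions. As $\sigma>0$ and $\sigma(\infty)=0$, also $\sigma'<0$.

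The substitution $y_i=x-x_i$ exhibits $e^{Nx^2}P\{x_{(1)}\le x\}$ as a multiple of the moment generating function of a positive, nondegenerate random variable. Thus $\sigma+2Nx$ is positive and has a positive derivative. In particular, $\sigma=-2Nx+O(1)$ as $x\to-\infty$.

Tracy and Widom (1994b) showed that
$$\sigma''^2=4(\sigma-x\sigma')^2-4\sigma'^2(\sigma'+2N).$$
It follows that $\sigma-x\sigma'$ never vanishes. It is positive at $x=0$, and hence everywhere.

Let $R_N=(\log G_{N,2})'$, $v_N=-R_N'$ and $\rho_N=R_N+sv_N$. The equation becomes
$$R_N''^2=\mathcal P_N(v_N,\rho_N),\qquad \mathcal P_N(v,\rho)=4v^3+4v\rho+N^{-2/3}\rho^2.$$
The inequality $\sigma-x\sigma'>0$ says that $\partial_\rho\mathcal P_N(v_N,\rho_N)>0$.

We have $R_N\sim N^{2/3}|s|$ at $-\infty$ and $R_N\to0$ at $+\infty$. So if $R_N-R_{N+1}$ were positive somewhere, it would have a positive maximum. At that point $v_N=v_{N+1}=v$, $\rho_N>\rho_{N+1}$ and $0\le R_N''\le R_{N+1}''$. But $\mathcal P_{N+1}$ is convex in $\rho$, so
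$$R_N''^2\ge\mathcal P_{N+1}(v,\rho_N)>\mathcal P_{N+1}(v,\rho_{N+1})=R_{N+1}''^2,$$
a contradiction. Hence $R_N\le R_{N+1}$, and integration gives $G_{N,2}\ge G_{N+1,2}$. ∎

## Appendix A: Proofs of the lemmas of Section 2

**Proof of Lemma 1.** (a) We have $w'=w^2-s-2q^2=r-q^2$. These two expressions show that $\liminf w'\ge0$ at $-\infty$ and at $+\infty$, respectively. Differentiating twice,
$$w'''=2w'(r+q^2)+2ww''-8w^2q^2.$$
At a negative minimum of $w'$ this would be negative, which is impossible. So $w'\ge0$. Since $q\to\infty$ at $-\infty$, it follows that $w>0$. Finally, $q(s+u)\le q(s)e^{-w(s)u}$ for $u\ge0$, which gives $R\le q^2/(2w)$.

(b) The function $R-s^2/4=q'^2-(q^2+s/2)^2$ is positive at $0$ and has nonnegative lower limit at $-\infty$. Its derivative is $-(q^2+s/2)$, so the function is nonnegative at each critical point. It is therefore nonnegative on $(-\infty,0]$.

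(c) Since $\mathrm{Ai}'^2-s\mathrm{Ai}^2=\int_s^\infty\mathrm{Ai}^2$, the ratio $-\mathrm{Ai}'/\mathrm{Ai}$ increases on $[0,\infty)$ from $w_0=0.72901\ldots$. The function $U=q/\mathrm{Ai}$ tends to $1$ and satisfies
$$-U'=2\,\mathrm{Ai}^{-2}\int_s^\infty U^3\mathrm{Ai}^4.$$
So $U$ decreases, which gives $w\ge w_0$ and $-U'\le U^3\mathrm{Ai}^2/(2w_0)$. Integrating the latter,
$$1-U(0)^{-2}\le\mathrm{Ai}'(0)^2/w_0<0.1.$$
Hence $q^2\le\mathrm{Ai}(0)^2/0.9<0.141<\frac7{24}w_0^2$ on $[0,\infty)$. ∎

**Proof of Lemma 2.** The identity in (4) is the logarithmic derivative of $D=4\zeta A^2$, and $\gamma_\nu\le\gamma_\mu$ is clear.

Let $I$ be the integral in (1), so that $A^3=D^{3/2}/(6I)$. Substitute $y=\Lambda_1/\Lambda_0$, where
$$\Lambda_0=(x-\nu)-u(x-\mu),\qquad \Lambda_1=\mu(x-\nu)-u\nu(x-\mu),\qquad 0<u<1.$$
The result is
$$A^{-3}=\frac{6(\mu-\nu)^2}{b^2}\int_0^1\frac{u^{1/2}\,du}{\Lambda_0\Lambda_1(\Lambda_0+\Lambda_1)}.$$
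The three factors in the denominator are positive affine functions of $x$, so their geometric mean is concave. Up to a constant, $A$ is a power mean of order $-3$ of these concave functions, and so is concave. Each factor divided by $x-\nu$ is nonincreasing. The same is then true of $A/(x-\nu)$, that is, $\alpha\le\gamma_\nu$.

The first inequality in (4) says that $J/I$ is nondecreasing, where $J=D^{3/2}f^{-6/5}$. Both $I$ and $J$ vanish at $\mu$, so it suffices that $J'/I'$ be nondecreasing. Let $\varphi=f'/f$. Then $-\varphi'\ge\varphi^2/2$ and $x\varphi<2$. Hence
$$\begin{aligned}f^{1/5}(J'/I')'&=3b^2-\tfrac32D'\varphi+D\big(\tfrac6{25}\varphi^2-\tfrac65\varphi'\big)\\&\ge3b^2\{1-\tfrac12\varphi(x-\mu)\}\{1-\tfrac12\varphi(x-\nu)\}>0.\end{aligned}$$

The last assertion says that $\alpha\le w(\zeta)$. Let $\delta=f/\{b(x-\nu)^2\}$. This is nonincreasing in $x$, and $\delta(\mu)\le1/4$ by (19) below. By (4), $\gamma_\mu\le\gamma_\nu+1/\zeta$, so
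$$\gamma_\nu^3=4\delta^2\zeta\gamma_\mu\le\tfrac14(\zeta\gamma_\nu+1).$$
If $\gamma_\nu>w$, then $\zeta<\gamma_\nu^2$ by (3), and $1<3\gamma_\nu^3$ by Lemma 1(c). This contradicts the last display. So $\alpha\le\gamma_\nu\le w$. ∎

## Appendix B: Three constants

Let $X=(1+b/N)^{1/2}$ and $Y=\{1+b/(N+a)\}^{1/2}$, so that $1<Y\le X$. Then
$$\frac\mu{\mu-\nu}=\frac{(X+Y)^2}{4XY},\qquad \frac{1+\mu}{\mu-\nu}=\frac{(1+XY)^2}{4XY},$$
$$K=4\{N(N+a)(N+b)(N+a+b)\}^{1/2}.$$
It follows that
$$\delta(\mu)=\frac{(X+X^{-1}+Y+Y^{-1})^2}{16b}\le\frac{(X+X^{-1})^2}{4b}\le\frac1b+\frac1{4N}.\tag{19}$$

Next, $\mu/K\le(X+3)/(4b^2)\le5/4$. Also $K\ge4(1+b)\ge8$ and $K\mu\ge K^2/b^2\ge16$. Therefore
$$27\varepsilon^3=\frac{(2\mu+1)^3}{2Kf(\mu)}\le\frac{4\mu+4+\mu^{-1}}K<6,$$
so that $\varepsilon^3\le1/3$.

Finally, we evaluate $\eta_N(\infty)$. Put $\Gamma_\beta(k)=\Gamma(\beta k/2)$, and let $b'=b$ for $\beta=2$ and $b'=b+1$ for $\beta=1$. Selberg's integral gives, at $x=\infty$,
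$$\frac{Z_{N,\beta}}{Z_{N-1,\beta}}=\frac{\Gamma_\beta(N)\,\Gamma_\beta(N+a)\,\Gamma_\beta(b'+1)\,\Gamma_\beta(b'+2)}{\Gamma_\beta(1)\,\Gamma_\beta(N+b'+1)\,\Gamma_\beta(N+a+b'+1)}.$$
Let $e_k=\sqrt2\,\Gamma(\frac{k+1}2)/\Gamma(\frac k2)$. This is the mean of a chi variable with $k$ degrees of freedom, so $e_k<\sqrt k$. By the duplication formula,
$$\eta_N(\infty)^2=4\,\frac{Z_{N,2}}{Z_{N-1,2}}\Big(\frac{Z_{N-1,1}}{Z_{N,1}}\Big)^2=\frac{e_N\,e_{N+a}\,e_{N+b+1}\,e_{N+a+b+1}}{b+1}<\frac K{4b}.$$
The last step uses $(k+b+1)/(b+1)\le(k+b)/b$, for $k=N$ and $k=N+a$.
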